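\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CF}{\widehat{CF}}
\newcommand{\HF}{\widehat{HF}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\PS}{\mathsf{PSPACE}}

\begin{document}

\title[Limits to computable bounds]{Limits to computable bounds for the Ozsv\'ath--Szab\'o concordance invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given a diagram of a knot $K$, we show that it is $\PS$-complete to decide whether the concordance invariant $\tau(K)$ vanishes. Hence, unless $\mathsf{P}=\PS$, no bounds computable in polynomial time determine $\tau$ to within $c^{1-\varepsilon}$ on diagrams with $c$ crossings. As a corollary, knot Floer homology, Heegaard Floer homology and the $d$-invariant are $\PS$-hard to compute. The same construction shows that the invariants $\tau$ defined over the different prime fields are linearly independent.
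\end{abstract}

\maketitle

\section{Statement of results}

\subsection{Introduction}

Knot Floer homology with coefficients in a field $\F$ gives a homomorphism
\[ \tau_\F : \mathcal{C} \to \Z \]
on the smooth concordance group, and $|\tau_\F(K)|$ is a lower bound for the slice genus of $K$ \cite{OS1,R}. We write $\tau$ for $\tau_{\F_2}$. Like Rasmussen's invariant $s$, it is defined using a chain complex of exponential size. For many knots that complex can be bypassed, thanks to the following estimate. It was found for $s$ by Lobb \cite{Lo} and Kawamura \cite{Ka}, and Lewark \cite{Le} extended it to all slice-torus invariants.

\begin{theorem}\label{lobb}
Let $D$ be a diagram of a knot $K$, with writhe $w$ and with $k$ Seifert circles. Let $k_+$ (respectively $k_-$) be the number of components of the graph whose nodes are the Seifert circles and whose edges are the positive (respectively negative) crossings. Then
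\[ w-k+2k_+-1 \;\leq\; 2\tau(K) \;\leq\; w+k-2k_-+1 . \]
\end{theorem}

The two bounds agree for positive, negative and alternating diagrams. One would like to know how far this can be pushed. Are there quickly computable bounds that are always tight, or at least always close?

For $\tau$ there is some reason for hope. The Jones polynomial is $\#\mathsf{P}$-hard \cite{JVW}, and so Khovanov homology is hard as well. But the Euler characteristic of knot Floer homology is the Alexander polynomial, which can be computed in polynomial time.

We show that the answer is nevertheless no, unless $\mathsf{P}=\PS$. Recall that $\PS$, the class of problems solvable with a polynomial amount of memory, contains $\mathsf{NP}$, $\mathsf{coNP}$ and $\mathsf{P}^{\#\mathsf{P}}$.

\subsection{Results}

Knots are given to algorithms as diagrams.

\begin{theorem}\label{main}
Deciding whether $\tau(K)=0$ is $\PS$-complete. It remains so for untwisted positive Whitehead doubles, which have trivial Alexander polynomial and $\tau\in\{0,1\}$. For every field $\F$, deciding whether $\tau_\F(K)=0$ is $\PS$-hard.
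\end{theorem}

In particular, unless $\mathsf{NP}=\PS$, the value of $\tau$ cannot always be certified by data of polynomial size that are checkable in polynomial time, such as a better diagram or a cobordism to a simpler knot. Approximation is also hard.

\begin{corollary}\label{bounds}
Let $0<\varepsilon<1$. Suppose that $L$ and $U$ are computable in polynomial time, and that every knot diagram $D$ with $c$ crossings satisfies
\[ L(D)\leq 2\tau(D)\leq U(D), \qquad U(D)-L(D)\leq c^{1-\varepsilon}. \]
Then $\mathsf{P}=\PS$.
\end{corollary}

Our construction also controls the dependence of $\tau_\F$ on the field.

\begin{theorem}\label{fields}
For each prime $p$ there is a knot $J_p$ such that $\tau_\F(J_p)>0$ if $\F$ has characteristic $p$, and $\tau_\F(J_p)=0$ otherwise. Hence $\tau_\Q,\tau_{\F_2},\tau_{\F_3},\tau_{\F_5},\ldots$ are linearly independent.
\end{theorem}

These results all follow from Theorem \ref{realize}, which needs two definitions. Simplicial chain complexes are always augmented, so that the empty face generates degree $-1$.

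\begin{definition}
A \emph{labelled complex} consists of finite nonempty sets $V$ and $\Lambda$, a list $\mathcal{N}$ of nonempty subsets of $V$, and a nonempty subset $r(v)\subseteq\Lambda$ for each $v\in V$. We write $X$ for the simplicial complex whose faces are the subsets of $V$ containing no member of $\mathcal{N}$. For $A\subseteq\Lambda$ we write $X_A$ for the full subcomplex on the vertices $v$ with $r(v)\subseteq A$.
\end{definition}

The size of a labelled complex is the size of the data $(V,\Lambda,\mathcal{N},r)$. The number of faces of $X$ may be exponentially larger.

\begin{definition}
A \emph{filling} over $\F$ is a chain map $\zeta$ from the simplex with vertex set $\Lambda$ to $X$, with coefficients in $\F$, such that $\zeta(\emptyset)=\emptyset$ and $\zeta(A)$ is a chain in $X_A$ for every $A\subseteq\Lambda$.
\end{definition}

\begin{theorem}\label{realize}
There is a polynomial-time algorithm that takes a labelled complex and returns a knot $K$ and an integer $g$ with the following property. For every field $\F$ we have $\tau_\F(K)\geq -g$, with equality if and only if there is no filling over $\F$.
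\end{theorem}

We shall write $J$ for the connected sum of $K$ with $g$ right-handed trefoils. Thus $\tau_\F(J)>0$ if there is a filling over $\F$, and $\tau_\F(J)=0$ if there is none.

\begin{proof}[Proof of Theorem \ref{main}]
We first show that $\tau$ can be computed in polynomial space. A diagram with $c$ crossings can be converted quickly to a grid diagram of size $k=O(c)$. The filtered grid complex \cite{MOS} has $k!$ generators, and each grading and each entry of its differential can be found in polynomial time. It is equivalent to a sum of shifted copies of the knot filtration of $\CF(S^3)$, of which only the unshifted copy has homology in degree $0$. So $\tau$ is determined by the ranks of certain submatrices of the differential. The rank of an $M\times M$ matrix over $\F_2$ can be found in space polynomial in $\log M$ \cite{Mu}, as required.

For hardness we use the following problem, which is $\PS$-complete \cite{GKMP}. We are given a Boolean formula in conjunctive normal form in $k$ variables, and two satisfying assignments $y^-,y^+\in\{0,1\}^k$. We must decide whether they are \emph{connected}, that is, joined by a path of satisfying assignments in which one variable changes at each step. We may assume that no clause contains a variable together with its negation. Put
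\[ \Lambda=\{-,+,1,\ldots,k\},\qquad V=\{v_-,v_0,v_+\}\cup\bigl(\{1,\ldots,k\}\times\{0,1\}\bigr), \]
and
\[ r(v_\pm)=\{\pm\},\qquad r(v_0)=\{-,+\},\qquad r(i,0)=r(i,1)=\{i\}. \]
We identify an assignment $y$ with the set of pairs $(i,y_i)$. The list $\mathcal{N}$ consists of
\begin{itemize}
\item for each clause, the set of pairs $(i,\epsilon)$ that together falsify it;
\item the sets $\{v_-,(i,1-y^-_i)\}$ and $\{v_+,(i,1-y^+_i)\}$ for all $i$;
\item the set $\{v_-,v_+\}$.
\end{itemize}
We claim that, over any field, a filling exists if and only if $y^-$ and $y^+$ are connected.

Suppose they are connected. A satisfying assignment $y$ defines a simplicial map $\sigma_y: i\mapsto(i,y_i)$ from the simplex on $\{1,\ldots,k\}$ to $X$. Write $\sigma_\pm$ for the maps defined by $y^\pm$. If $y$ and $y'$ are consecutive on the path, then $\{v_0\}\cup y\cup y'$ is a face of $X$. Summing the prism operators between $\sigma_y$ and $\sigma_{y'}$ along the path gives an operator $P$ with
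\[ \partial P+P\partial=\sigma_+-\sigma_- , \]
such that $PI$ is a chain in $X_I$ and the join $v_0*PI$ is a chain in $X$. For $I\subseteq\{1,\ldots,k\}$ set
\begin{align*}
\zeta(I)&=\sigma_-I, & \zeta(+\,I)&=v_+*\sigma_+I-PI,\\
\zeta(-\,I)&=v_-*\sigma_-I, & \zeta(-+I)&=v_-v_0*\sigma_-I+v_0v_+*\sigma_+I-v_0*PI .
\end{align*}
The rule $\partial(v*c)=c-v*\partial c$ shows that $\zeta$ is a chain map. So it is a filling.

Conversely, let $\zeta$ be a filling. Let $\ell$ be the simplicial map from $X$ to the simplex on $\Lambda$ that sends $v_-$ to $-$, sends $v_0$ and $v_+$ to $+$, and sends $(i,\epsilon)$ to $i$. It takes $X_A$ into the face $A$, so $\ell_*\zeta(A)=A$ by induction on $|A|$. The only face of $X$ that $\ell$ maps bijectively to $\Lambda$ is $\rho=\{v_-,v_0\}\cup y^-$. Hence $\rho$ has coefficient $\pm1$ in $\zeta(\Lambda)$.

Order the vertices with $v_-,v_0,v_+$ first and the pairs $(i,\epsilon)$ following lexicographically. Let $f$ be the cochain equal to $1$ on $\{v_0\}\cup y$ for each $y$ connected to $y^-$, and to $0$ on all other faces. It vanishes on $X_A$ for $A\neq\Lambda$, so $f(\partial\zeta(\Lambda))=0$. Now $\delta f$ vanishes on each face $\{v_0\}\cup y\cup y'$, since the two terms are both zero or cancel. If $y^+$ were not connected to $y^-$, then $\delta f$ would be $\pm1$ on $\rho$ and zero elsewhere, giving $f(\partial\zeta(\Lambda))=\pm1$. This proves the claim.

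So $\tau_\F(J)>0$ if $y^-$ and $y^+$ are connected, and $\tau_\F(J)=0$ otherwise. Since $\PS$ is closed under complement, this proves hardness over every field. Finally, Hedden \cite{He} showed that the untwisted positive Whitehead double of $J$ has $\tau=1$ if $\tau(J)>0$, and $\tau=0$ otherwise.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bounds}]
Let $D$ have $c\geq 1$ crossings and $\tau(D)\in\{0,1\}$. Let $D'$ be the connected sum of $M=c^{\lceil1/\varepsilon\rceil}$ copies of $D$. If $\tau(D)=0$ then $U(D')\leq(Mc)^{1-\varepsilon}\leq M$. If $\tau(D)=1$ then $U(D')\geq2M$. So we can find $\tau(D)$ in polynomial time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fields}]
Let $X$ be the mapping cylinder of a degree $p$ map of circles. Triangulate it so that the domain circle is a full subcomplex with three vertices $1,2,3$. Put $\Lambda=\{1,2,3\}$ and $r(i)=\{i\}$, and let $r(v)=\Lambda$ for all other vertices. A filling is forced on the proper faces of $\Lambda$. So one exists exactly when the domain circle is null-homologous over $\F$, that is, when $p=0$ in $\F$. Take $J_p=J$.

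Evaluating a linear relation on $J_p$ shows that the coefficient of $\tau_{\F_p}$ vanishes. Evaluating on a trefoil then shows that the coefficient of $\tau_\Q$ vanishes.
\end{proof}

We know of no hardness result for $\tau$ in the literature. The closest results we know of are the $\mathsf{NP}$-hardness of the $4$-ball Euler characteristic of links \cite{dMRST}, and the work on the complexity of Khovanov homology in \cite{KS}. For the dependence of $s$ on the field, see \cite{LZ} and the references there.

The proof of Theorem \ref{realize} borrows several ideas. The way that we isolate subcomplexes comes from the description of contact classes by Honda, Kazez and Mati\'c \cite{HKM1,HKM2}. Lemma \ref{adapted} combines a finger move of Baldwin and Vela-Vick \cite{BV} with Juh\'asz's picture of the extremal knot Floer group \cite{J2}. The collar used in its proof is Auroux's diagram for the strands algebra \cite{A}. Simplicial complexes were found in extreme Khovanov homology in \cite{GMS}, and lattices of states like ours go back to Kauffman's clock theorem \cite{Kf}.

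\section{Proof of main results}

It remains to prove Theorem \ref{realize}. We encode the labelled complex in a pattern of polygons, and we place these polygons in a Heegaard diagram for $S^3$. They then generate a summand of the bottom level of the filtration induced by a certain knot. The main point is to arrange that the map from that level to $\HF(S^3)$ reads off the coefficient of a single generator.

We assume familiarity with \cite{OS1,OS2}. Fix a field $\F$. For a pointed Heegaard diagram $(S,\boldsymbol\alpha,\boldsymbol\beta,w)$ of $S^3$, the complex $\CF$ is defined over $\Z$ using coherent orientations and then tensored with $\F$.

At each crossing $p$ of an $\alpha$-curve and a $\beta$-curve, two opposite quadrants are \emph{initial} and the other two are \emph{terminal}. The convention is that a domain $D$ from $\x$ to $\y$ satisfies
\begin{equation}\label{corner}
\x(p)-\y(p)=\sum_{\text{initial}}D\;-\sum_{\text{terminal}}D .
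\end{equation}
Here $\x(p)$ is $1$ if $p\in\x$ and $0$ otherwise, and the sums are of multiplicities. We use three standard facts.
\begin{itemize}
\item Only non-negative domains contribute to the differential.
\item Suppose a domain is a disjoint union of $k$ embedded polygons with convex corners, containing no coordinates of $\x$ or $\y$ other than those corners. Then it has Maslov index $k$, and if $k=1$ it contributes $\pm1$ \cite[\S9]{R}.
\item Any two generators are joined by exactly one domain with $n_w=0$. So if we give some regions weight $0$ and the rest weight $1$, then weighted area defines a filtration of $\CF$. The associated graded differential counts only domains supported in the regions of weight $0$.
\end{itemize}

\subsection{Seifert surfaces in Heegaard surfaces}

\begin{definition}
Let $F\subset S$ be a compact subsurface of genus $g\geq1$ with connected boundary. We call $F$ \emph{adapted} if the following hold.
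\begin{enumerate}
\item Exactly $2g$ of the $\alpha$-curves meet $F$, each in one arc, and these arcs cut $F$ into a disc.
\item Exactly $2g$ of the $\beta$-curves meet $F$, each in one arc. The $k$th of these arcs is a small translate of the $k$th $\alpha$-arc and crosses it once, at a point $c_k$. So the arcs cut $F$ into $4g$ thin triangles and one big region.
\item The big region contains $w$ and the initial quadrants at every $c_k$.
\end{enumerate}
We write $C(F)\subset\CF$ for the span of the generators containing all the $c_k$.
\end{definition}

\begin{lemma}\label{adapted}
Let $F$ be adapted, of genus $g$.
\begin{enumerate}
\item[(a)] A non-negative domain with $n_w=0$ that starts at a generator of $C(F)$ also ends at one. It vanishes on $F$ and has no boundary along any curve that meets $F$. In particular $C(F)$ is a subcomplex.
\item[(b)] We have $\tau_\F(\partial F)\geq-g$, with equality if and only if $H_*(C(F))\to\HF(S^3)$ is nonzero.
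\end{enumerate}
\end{lemma}

\begin{proof}
(a) At $c_k$, equation \eqref{corner} reads $1-\y(c_k)=-\sum_{\text{terminal}}D$. So $c_k\in\y$, and $D$ vanishes on the thin triangles and hence on $F$. Along a curve through $c_k$ the boundary of $D$ is a multiple of the whole curve. That multiple is zero because $D$ vanishes near $c_k$.

(b) Put $N=4g$. Near $\partial F$ the curves form $N$ $\alpha$-strands and $N$ $\beta$-strands. All the thin triangles are terminal, so we can number the strands around $\partial F$ in such a way that $\beta$-strand $j$ comes just after $\alpha$-strand $j$. In a collar outside $F$, isotope the $\beta$-strands forwards, keeping their order, until they all lie after $\alpha$-strand $N$. Then bring them back again.

The continuation maps for this isotopy and its inverse, and the homotopies relating them, count discs with $n_w=0$. These discs have non-negative multiplicities on $F$, where nothing moves. By the argument for (a), all these maps preserve $C(F)$. So it suffices to prove (b) for the new diagram.

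Let $K'$ be the circle in the collar at which the strands have moved furthest, and let $F'\supset F$ be the subsurface it bounds. In $F'\setminus F$, $\beta$-strand $i$ crosses $\alpha$-strand $l$ once for each $i<l$, at a point that we call $(i,l)$. For $0\leq i\leq l\leq N$, let $\rho_{i,l}$ be the part of $F'\setminus F$ lying between $\beta$-strands $i$ and $i+1$ and between $\alpha$-strands $l$ and $l+1$. Then $\rho_{l,l}$ continues the big region, $\rho_{l-1,l}$ continues a thin triangle, and $\rho_{0,l}$ and $\rho_{i,N}$ meet $K'$.

Move $w$ within its region to $K'\cap\rho_{0,0}$, and place $z$ on $K'\cap\rho_{0,N}$. These points divide $K'$ into an arc $I_\alpha$ crossing only $\alpha$-curves and an arc $I_\beta$ crossing only $\beta$-curves. So we have a doubly pointed diagram for $K'$, which is isotopic to $\partial F$.

The region containing $\rho_{l-1,l}$ has a terminal corner at some $c_k$, so its next corner $(l,l+1)$ is initial. All the crossings $(i,l)$ look alike. Hence, writing $m_{i,l}$ for the multiplicity of $D$ in $\rho_{i,l}$, equation \eqref{corner} becomes
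\[ \x(i,l)-\y(i,l)=m_{i-1,l-1}+m_{i,l}-m_{i-1,l}-m_{i,l-1}. \]
Let $n(\x)$ be the number of coordinates of $\x$ in $F'$, and let $n_j(\x)$ be the number of its coordinates $(i,l)$ with $i\leq j<l$. Summing \eqref{corner} over the corresponding crossings gives
\begin{align}
n(\x)-n(\y)&=n_w(D)-n_z(D),\label{alex}\\
n_j(\x)-n_j(\y)&=m_{0,j}+m_{j,N}-m_{0,N}-m_{j,j}.\label{supp}
\end{align}
The Chern class formula for the Alexander grading \cite[Proposition 1.3]{HL}, applied to the relative periodic domain $F'$, gives
\[ A(\x)=\pm\tfrac12\bigl(\chi(F')+2n(\x)-1\bigr)=\pm(n(\x)-g), \]
where the sign depends on the orientation of $K'$. Since $A(\x)-A(\y)=n_z-n_w$, equation \eqref{alex} shows that $A(\x)=g-n(\x)$.

We have $n(\x)\leq2g$, so $\tau_\F\geq-g$. Equality holds exactly when the subcomplex $B$ spanned by the generators with $n(\x)=2g$ maps nontrivially to $\HF(S^3)$. It is therefore enough to show that the inclusion $C(F)\subset B$ is a quasi-isomorphism.

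Give weight $0$ to the regions contained in the interior of $F'$, and weight $1$ to the rest. The associated graded complex of $B$ is a sum of complexes $B_{\x'}$, one for each choice $\x'$ of the coordinates outside $F'$. Each $B_{\x'}$ is the Floer complex of the arcs in $F'$, with the regions that meet $K'$ forbidden.

To compute its homology, glue a mirror copy of $F'$ to $F'$ along $I_\alpha$ and double the $\alpha$-arcs into it. Glue a second copy along $I_\beta$ and double the $\beta$-arcs into it. The result is a sutured Heegaard diagram whose complex is $B_{\x'}$. Each family of arcs cuts $F'$ into a disc, so the sutured manifold consists of two copies of $F'\times[0,1]$ glued along $F'$. This is a product, and so $H_*(B_{\x'})\cong\F$ \cite[Proposition 9.4]{J1}.

By \eqref{supp}, the differential of $B_{\x'}$ preserves every $n_j$. The only generator on which all the $n_j$ vanish is the one containing all the $c_k$. This generator spans a direct summand, so it generates the homology. Thus $C(F)\subset B$ is a quasi-isomorphism on associated graded complexes, and hence is a quasi-isomorphism.
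\end{proof}

\subsection{A complex of states}

Fix a labelled complex. We form a directed graph $G$ with black and white nodes. The black nodes are the elements of $V$ and one extra node $o$. The white nodes are the elements of $\Lambda$ and of $\mathcal{N}$. The arrows are
\[ o\to\lambda\quad(\lambda\in\Lambda),\qquad \lambda\to v\quad(\lambda\in r(v)),\qquad v\to N\quad(v\in N\in\mathcal{N}). \]
A \emph{state} is a set $Z$ of nodes such that if $p\to q$ and $q\in Z$, then $p\in Z$. Let $E$ be the vector space with the states as basis, and let
\begin{equation}\label{diff}
\partial Z=\sum_{p\notin Z\text{ black}}\pm(Z\cup\{p\})+\sum_{p\in Z\text{ white}}\pm(Z\setminus\{p\}),
\end{equation}
where only those terms that are states are kept. We allow any signs for which $\partial^2=0$ over $\Z$.

\begin{lemma}\label{states}
There is a cycle of $E$ with nonzero coefficient on the empty state if and only if there is no filling over $\F$.
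\end{lemma}

\begin{proof}
The states form a distributive lattice, so its Hasse diagram becomes simply connected when the squares are filled in. Around each square, $\partial^2=0$ forces the product of the four signs to be $-1$. Any two choices of signs therefore differ by a rescaling of the basis. So we may order the nodes, with $o$ first, then $\Lambda$, then $V$, then $\mathcal{N}$, and take the sign of the term for $p$ to be $(-1)^{\#\{q\in Z\,:\,q<p\}}$.

The nonempty states span a subcomplex $E'$, and $\partial\emptyset=\{o\}$. So the required cycle exists exactly when $\{o\}$ is a boundary in $E'$.

The states $Z$ for which $Z\cap V$ is not a face of $X$ span a subcomplex of $E'$. This subcomplex is acyclic. Indeed, filter it so that $Z\cap\Lambda$ and $Z\cap V$ are preserved in the associated graded complex. Each graded piece is then the cube on the nonempty set of those $N\in\mathcal{N}$ that are contained in $Z\cap V$.

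We may therefore pass to the quotient $E''$. It has as basis the pairs $(A,\sigma)$, where $A\subseteq\Lambda$ and $\sigma$ is a face of $X_A$. The state $\{o\}$ becomes $(\emptyset,\emptyset)$. This is not a boundary exactly when some linear functional $f$ vanishes on all boundaries and has $f(\emptyset,\emptyset)=1$. We may take $f$ homogeneous, and so supported on the pairs with $|A|=|\sigma|$. Put $\zeta(A)=\sum_\sigma f(A,\sigma)\,\sigma$, a chain in $X_A$. Then $f$ vanishes on boundaries if and only if
\[ \zeta(\partial A)+(-1)^{|A|}\,\partial\zeta(A)=0\quad\text{for all }A . \]
After multiplying $\zeta(A)$ by a sign that depends only on $|A|$, this says that $\zeta$ is a filling.
\end{proof}

\subsection{The polygons}

For each node $p$ of $G$ take a polygon $\Pi_p$ with an even number of corners. Call its sides alternately $\alpha$-sides and $\beta$-sides, and its corners alternately \emph{entrances} and \emph{exits}. Orient the polygons so that the entrances of black polygons are initial and the entrances of white polygons are terminal.

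For each arrow $p\to q$, glue an exit of $\Pi_p$ to an entrance of $\Pi_q$, using each corner at most once. We allow ourselves to repeat the arrows $o\to\lambda$, which does not change the states. Corners that are not glued are \emph{free}. We arrange that
\begin{itemize}
\item every white polygon has a free exit and no free entrance;
\item every black polygon has a free entrance;
\item the total number $n$ of free entrances is even.
\end{itemize}
To do so, give $\Pi_N$ exactly $|N|$ entrances. If $\lambda$ has $d$ outgoing arrows, give $\Pi_\lambda$ exactly $d+1$ entrances and use $d+1$ copies of $o\to\lambda$. Then make the black polygons large enough.

Every arrow joins nodes of different colours, so two glued corners are both initial or both terminal. We can therefore thicken the union of the polygons to a connected oriented surface $R$, in which glued corners are opposite quadrants at a crossing of an $\alpha$-arc and a $\beta$-arc.

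Let $x_1,\ldots,x_n$ be the free entrances. Starting from $x_i$, follow an $\alpha$-side to an exit. If this exit is glued, continue along an $\alpha$-side of the next polygon, and so on. Since $G$ has no directed cycles, we reach a free exit, and from there we continue straight on to $\partial R$. Call the resulting arc $a_i$. Define $b_i$ in the same way using $\beta$-sides.

The $a_i$ are disjoint, the $b_i$ are disjoint, and together they contain every side of every polygon. The points of $a_i\cap b_j$ are corners of polygons, and every corner arises in this way. Each region cut out by the arcs is a polygon $\Pi_p$ or meets $\partial R$. A \emph{matching} is a set of corners with exactly one on each $a_i$ and exactly one on each $b_j$. One matching is $\x^0=\{x_1,\ldots,x_n\}$.

We shall want both $R$ and the oriented surface $R^+$ to have connected boundary, where $R^+$ is obtained from $R$ by attaching, for each $i$, a band from the end of $a_i$ to the end of $b_i$. We achieve this by adding $1$-handles to $R$, away from the ends of the arcs. Since $n$ is even, the two numbers of boundary components have the same parity.
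\begin{itemize}
\item If both boundaries are disconnected, some pair of points of $\partial R$ lies on different components of both. A handle joining these points lowers both numbers.
\item If just one is disconnected, then it has at least three components. A handle joining two of them keeps the sum of the two numbers fixed and returns us to the first case.
\end{itemize}
So $O(n+|\partial R|)$ handles suffice, where $|\partial R|$ is the number of boundary components. We go on calling the enlarged surface $R$.

\subsection{The knot}

Write $R$ as a disc with $1$-handles. Embed it in $S^3$ by plumbing a negative Hopf band onto a disc along one chord for each handle \cite{Ru2}. The image is a fibre surface \cite{St} whose mirror image is quasipositive \cite{Ru1}. So if $g_0$ is the genus of $R$, then by \cite{Li}
\begin{equation}\label{fibre}
\tau_\F(\partial R)=-g_0 .
\end{equation}

Take the Heegaard diagram of this open book as in \cite{HKM1}. Its surface is the union of two nearby pages $F_0$ and $F_1$, with the $\alpha$-handlebody between them. Call its curves the \emph{old} curves. On $F_0$ the old $\beta$-arcs are translates of the old $\alpha$-arcs, and we choose the direction of translation and the basepoint $w$ so that $F_0$ is adapted.

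We draw the polygons and the arcs $a_i,b_i$ on $F_1$, choosing the embedding of $R$ so that its orientation agrees with that of the Heegaard surface. Choose a small disc $D_i$ around $x_i$. Give it coordinates in which $x_i$ is the origin, $a_i$ leaves along the positive horizontal axis, and $b_i$ leaves along the positive vertical axis. The first quadrant lies in a polygon and is initial. The second and fourth quadrants are terminal. Let $a_i'$ be a close parallel copy of $a_i$ that starts inside the fourth quadrant.

Isotope the old curves within $F_1$ as follows. All of them should miss the discs $D_i$, and small half-discs around the ends of the $a_i$ and $b_i$ on $\partial F_1$. The old $\alpha$-curves should also miss $a_i$ and $a_i'$, and the old $\beta$-curves should also miss $b_i$. This is achieved by pushing them along $a_i$ or $b_i$ and across $D_i$.

For each $i$ we now stabilize twice.
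\begin{itemize}
\item Add a tube in the $\beta$-handlebody running parallel to $b_i$. Its near foot is on the negative vertical axis of $D_i$, and its far foot is in the half-disc at the end of $b_i$. Let $\beta_i$ be the curve obtained by extending $b_i$ through $x_i$ and closing it up along this \emph{$\beta$-tube}.
\item Add a tube in the $\alpha$-handlebody running parallel to $a_i'$. Its near foot is at the start of $a_i'$, and its far foot is in the half-disc at the end of $a_i$. Let $\alpha_i'$ be $a_i'$ closed up along this \emph{$\alpha$-tube}, and let $\beta_i'$ be a meridian of this tube.
\end{itemize}
The remaining curve $\alpha_i$ is obtained by sliding a meridian of the $\beta$-tube over $\alpha_i'$. Explicitly, it runs from $x_i$ along $a_i$ and returns along the $\alpha$-tube beside $\alpha_i'$. It then passes around the near foot of the $\beta$-tube, and arrives back at $x_i$ along the negative horizontal axis. We have constructed a Heegaard diagram $(S,\boldsymbol\alpha,\boldsymbol\beta,w)$ for $S^3$, in which $F_0$ is still adapted.

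The curve $\beta_i'$ meets only $\alpha_i$, at a point $p_i$, and $\alpha_i'$, at a point $c_i$. The curves $\alpha_i$ meet the curves $\beta_j$ exactly at the corners of the polygons. Each corner $y\neq x_i$ on $\alpha_i$ has a neighbour $y'$ on $\alpha_i'$, and these are all the points at which $\alpha_i'$ meets the $\beta_j$.

Let $Q_i$ be the thin strip between $\alpha_i$ and $\alpha_i'$ that starts at the first corner after $x_i$, follows $a_i$, and continues along the $\alpha$-tube until it reaches $\beta_i'$. It lies on the same side of $\alpha_i$ as the fourth quadrant at $x_i$. So at every crossing on $\alpha_i$, the quadrant that lies on this side and ahead of the crossing is terminal. It follows that the part of $Q_i$ between $y$ and $\beta_i'$ is a rectangle from $\{p_i,y'\}$ to $\{c_i,y\}$.

Next we define a path $\gamma_i$ in $S$. It starts on $\partial F_0$ at the end of $b_i$ and runs along the $\beta$-tube to its near foot. Staying between $\alpha_i$ and $\alpha_i'$, it crosses to the near foot of the $\alpha$-tube and runs along that tube to $c_i$. It passes diagonally through $c_i$, and continues along the tube to $\partial F_0$ at the end of $a_i$. The path $\gamma_i$ meets the Heegaard curves only at $c_i$. There it misses the quadrant in $Q_i$, so it passes through the two initial quadrants.

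Let $F\subset S$ be the union of $F_0$ with thin bands along $\gamma_1,\ldots,\gamma_n$. Then $F\cong R^+$ has connected boundary, and it is adapted, of genus $g=g_0+n/2$. We define
\[ K=\partial F . \]
Thus $K$ is obtained from the boundary of a plumbing of Hopf bands by $n$ band moves. The $i$th band runs on one side of a page along $b_i$ and on the other side along $a_i$. The plumbing, the arcs and the tubes are explicit and of polynomial size, and the old curves play no part in the definition of $K$. So a diagram of $K$ can be produced in polynomial time.

\subsection{The calculation}

We have subcomplexes $C(F)\subset C(F_0)\subset\CF$. A generator of $C(F_0)$ contains, for each $i$, either $c_i$ and a corner on $\alpha_i$, or $p_i$ and a point $y'$ on $\alpha_i'$. So these generators correspond to pairs $(\x,I)$, where $\x$ is a matching and
\[ I\subseteq\{i : x_i\notin\x\} \]
is the set of indices for which $p_i$ is used. The generators of $C(F)$ are those with $I=\emptyset$.

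\begin{lemma}\label{functional}
The map $\phi:C(F_0)\to\F$ that takes the coefficient of $(\x^0,\emptyset)$ is a chain map and a quasi-isomorphism.
\end{lemma}

\begin{proof}
Let $D$ be a non-negative domain with $n_w=0$ from $(\x,I)$ to $(\x^0,\emptyset)$. By Lemma \ref{adapted}(a), it vanishes at every point that can be joined to $\partial F_0$ crossing only old curves. This applies to the second quadrant at $x_i$, which lies in a region of $R$ that meets $\partial R$. It also applies to the fourth quadrant, which is joined to $\partial F_0$ along the $\beta$-tube. These are the terminal quadrants, so \eqref{corner} gives $x_i\in\x$ for every $i$. Hence $(\x,I)=(\x^0,\emptyset)$ and $D=0$. This shows that $\phi$ is a chain map.

Now give weight $0$ to the regions contained in the strips $Q_i$, and weight $1$ to the rest. Consider a non-negative domain between generators of $C(F_0)$ that is supported in the strips. By \eqref{corner}, its multiplicity can change along $Q_i$ only at a $\beta$-segment that has a coordinate of one generator at one end and a coordinate of the other generator at the other end. Each generator has just one coordinate on $\alpha_i$ and one on $\alpha_i'$, and one of these two lies on $\beta_i'$. So the part of the domain in $Q_i$ is zero or is one of the rectangles from $\{p_i,y'\}$ to $\{c_i,y\}$. The associated graded differential is therefore
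\[ (\x,I)\longmapsto\sum_{i\in I}\pm(\x,I\setminus\{i\}). \]
For fixed $\x$ this is the cube on $\{i:x_i\notin\x\}$, which is acyclic unless $\x=\x^0$. So $\ker\phi$ is acyclic.
\end{proof}

\begin{lemma}\label{summand}
The complex $C(F)$ has a direct summand that is spanned by generators and is isomorphic to $E$, with $\x^0$ corresponding to the empty state.
\end{lemma}

\begin{proof}
By Lemma \ref{adapted}(a), a domain contributing to the differential of $C(F)$ vanishes on $F$ and has boundary only along the $\alpha_i$ and $\beta_j$. Every region of $S$ cut out by these curves is a polygon $\Pi_p$ or meets $F$. So the domain is a sum of polygons.

Let $e_p$ be the formal sum of the exits of $\Pi_p$ minus the sum of its entrances. It follows that the matchings of the form
\[ \x^0+\sum_p k_p e_p\qquad(k_p\in\Z) \]
span a direct summand. In such a sum, a free entrance of a black polygon $\Pi_p$ has coefficient $1-k_p$, and a free exit of a white polygon $\Pi_p$ has coefficient $k_p$. The corner belonging to an arrow $p\to q$ has coefficient $k_p-k_q$. So all the coefficients lie in $\{0,1\}$ exactly when $k$ is the indicator function of a state $Z$. In that case the sum is a matching $\x_Z$, since the coefficients along each $a_i$ and each $b_j$ add up to $1$.

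The domain from $\x_Z$ to $\x_{Z'}$ is
\[ \sum_{p\text{ black}}(k_p'-k_p)\Pi_p+\sum_{p\text{ white}}(k_p-k'_p)\Pi_p . \]
It is non-negative exactly when $Z'$ is obtained from $Z$ by adding black nodes and removing white ones. No added node is joined by an arrow to a removed node, since otherwise $Z$ or $Z'$ would not be a state. So the domain is a disjoint union of polygons. It has index $1$ exactly when it is a single polygon, and then it contributes $\pm1$. This is the differential \eqref{diff}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
By \eqref{fibre} and Lemma \ref{adapted}(b) applied to $F_0$, the map $H_*(C(F_0))\to\HF(S^3)$ is nonzero. By Lemma \ref{functional} it is therefore an isomorphism. So a cycle of $C(F)$ is nonzero in $\HF(S^3)$ exactly when its coefficient on $\x^0$ is nonzero.

Now apply Lemma \ref{adapted}(b) to $F$. We find that $\tau_\F(K)\geq-g$, with equality if and only if some cycle of $C(F)$ has nonzero coefficient on $\x^0$. By Lemmas \ref{summand} and \ref{states}, this happens if and only if there is no filling over $\F$.
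\end{proof}

\section{Generalizations to other invariants}

In this section coefficients are in $\F_2$. We write $D_+(J,t)$ for the $t$-twisted positive Whitehead double of $J$, and $\epsilon(J)\in\{-1,0,1\}$ for Hom's invariant. The following are known for every knot $J$.
\begin{enumerate}
\item The number $\dim\HFK(D_+(J,t),1)-|t-2\tau(J)|$ does not depend on $t$ \cite[Theorem 1.2]{He}.
\item The number $\dim\HF(S^3_p(J))-|p-2\tau(J)+\epsilon(J)|$ does not depend on the positive integer $p$ \cite{Ha}.
\item If $J$ has genus at most one and $\tau(J)\geq0$, then $d(S^3_1(J))=-2\tau(J)$. This follows from Sato's theorem that such a knot is $\nu^+$-equivalent to the unknot or to a trefoil \cite{Sa}.
\end{enumerate}
So the hardness of $\tau$ passes to the Floer groups themselves.

\begin{corollary}
Given a knot diagram, each of the following is $\PS$-hard to compute under polynomial-time Turing reductions:
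\begin{itemize}
\item the dimension of $\HFK(K,1)$, even when $K$ has genus at most one;
\item the dimension of $\HF$ of an integer surgery on $K$;
\item the $d$-invariant of the homology sphere $S^3_1(K)$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $J$ be one of the Whitehead doubles in Theorem \ref{main}, so that $\tau(J)\in\{0,1\}$. By (1), we have $\tau(J)=0$ if and only if
\[ \dim\HFK(D_+(J,2),1)>\dim\HFK(D_+(J,0),1). \]
The number $2\tau-\epsilon$ for $J\#J$ is at most $1$ if $\tau(J)=0$, and at least $3$ if $\tau(J)=1$. So by (2), we have $\tau(J)=0$ if and only if
\[ \dim\HF(S^3_2(J\#J))>\dim\HF(S^3_1(J\#J)). \]
The last case is immediate from (3).
\end{proof}

\begin{remark}
The proof of Theorem \ref{realize} relies on Heegaard diagrams throughout. It gives no hardness result for $s$ or for the slice genus itself.
\end{remark}

\end{document}
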